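\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\H{\mathbb H}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cI{\mathcal I}\def\cY{\mathcal Y}\def\cF{\mathcal F}
\def\b{\beta}\def\g{\gamma}\def\s{\sigma}\def\d{\delta}
\def\e{\varepsilon}\def\L{\Lambda}\def\G{\Gamma}\def\o{\omega}
\def\rad{\operatorname{rad}}\def\trel{t_{\rm rel}}\def\tmix{t_{\rm mix}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Homogeneous nucleation for Glauber dynamics in large volumes\\
at all subcritical temperatures: Langer's prefactor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional Ising model with Glauber dynamics, at an arbitrary fixed temperature below the critical one, in a magnetic field $h\downarrow0$. We prove that supercritical droplets appear at a rate per unit volume that lies between two constant multiples of $h^3e^{-\G/h}$, where $\G/h$ is the free energy of the critical Wulff droplet. The exponential factor was identified by Schonmann and Shlosman. The power $h^3$ is the one predicted by Langer's theory of nucleation. On a torus $\L$ of side at least a large multiple of $1/h$ and volume at most $e^{\theta/h}$, $\theta<\G$, the average nucleation time from the all-minus configuration is of order $e^{\G/h}/(h^3|\L|)$. In a supercritical Wulff-shaped box with minus boundary conditions the mixing time is of order $h^{-1}e^{\G/h}$. The main new tool is a flow that inflates a droplet by sending unit displacements along its boundary.
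\end{abstract}

\section{Introduction and main results}

\subsection{Background}

Bovier, den Hollander and Spitoni \cite{BHS}, extending work of Bovier and Manzo \cite{BM}, computed the average nucleation time of the two-dimensional Ising model in large volumes, prefactor included, when the field is fixed and the temperature tends to zero. In that limit the critical droplet has one of finitely many explicit shapes. Their wider aim was to obtain sharp estimates in situations where entropy matters. The basic example is the regime in which the temperature is \emph{fixed} and the field $h$ tends to zero (see also \cite[Chapter 22]{BH}). The critical droplet is then a fluctuating curve of length of order $1/h$ between two fluctuating phases.

For this regime, Langer's theory \cite{L}, as developed by G\"unther, Nicole and Wallace \cite{GNW}, predicts a nucleation rate per unit volume proportional to $h^3e^{-\G/h}$. Rikvold, Tomita, Miyashita and Sides \cite{RTMS} discuss this prediction and test it numerically. Schonmann and Shlosman \cite{SS} proved that the exponential scale is given by the Wulff construction. Gaudilli\`ere, Milanesi and Vares \cite{GMV} proved that the transition time in a Wulff-shaped box is asymptotically exponential, on a time scale $e^{[\G+o(1)]/h}$. As far as we know, the factor $e^{o(1/h)}$ left open by these works has not been shown even to be polynomial.

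We determine this factor up to multiplicative constants, at every subcritical temperature. This requires the weight of the critical droplets up to constants. It also requires that the area of a droplet diffuses at a rate proportional to its perimeter. Known mixing estimates for Ising interfaces are too weak for the latter. The best one, due to Ganguly and Gheissari \cite{GG}, is polynomial with an unspecified exponent. Like them, we condition on the interface and use Ornstein--Zernike theory. We do not prove that the interface mixes, however. We construct one efficient way of inflating a droplet, and then use monotonicity to compare the inflated droplet with a fresh one.

\subsection{Ising spins subject to Glauber dynamics in a small field}

Let $\L$ be a square box in $\Z^2$ with periodic boundary conditions. For $\s\in\{-1,+1\}^\L$ put
\[
H(\s)=-\frac12\sum_{\{x,y\}:\,x\sim y}\s(x)\s(y)-\frac h2\sum_x\s(x).
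\]
Under the dynamics $(\s_t)_{t\ge0}$ the spin at $x$ flips at rate $e^{-\b[H(\s^x)-H(\s)]_+}$, where $\s^x$ is the flipped configuration. The all-minus configuration is denoted by $\boxminus$. Throughout,
\[
\b>\b_c=\log(1+\sqrt2)\ \text{ is fixed},\qquad h\downarrow0 .
\]
The spontaneous magnetization and the Wulff shape are
\[
m=(1-\sinh^{-4}\b)^{1/8},\qquad
W=\{t\in\mathbb R^2\colon\cosh t_1+\cosh t_2\le\cosh^2\b/\sinh\b\}.
\]
The surface tension, multiplied by $\b$, is $\tau(x)=\max_{t\in W}t\cdot x$. With $|W|$ the area of $W$, put
\[
R=\frac1{\b mh},\qquad A_c=|W|R^2,\qquad \G=\frac{|W|}{\b m}.
\]
A droplet $rW$ has free energy
\[
\Phi(r)=2|W|r-|W|r^2/R=|W|R-|W|(r-R)^2/R .
\]
Thus $RW$ is the critical droplet, $A_c$ is its area, and $\Phi(R)=|W|R=\G/h$.

Contours are defined with the usual rounding rule \cite[Section 3.1]{DKS}, and clusters are the regions into which they cut the lattice. For $b>1$, let $\cD_b$ be the set of configurations with a plus cluster that winds around $\L$ or whose outer contour encloses an area at least $b^2A_c$. The \emph{nucleation time} $T_b$ is the hitting time of $\cD_b$, and the \emph{nucleation rate} is
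\[
\lambda_b(\L)=-\lim_{t\to\infty}\frac1t\log\P_\boxminus(T_b>t).
\]
We write $f\asymp g$ if $f/g$ is bounded away from $0$ and $\infty$ for small $h$, uniformly in $\L$.

\begin{theorem}\label{main}
For all $\b>\b_c$ and $b>1$ there is a $K<\infty$ such that the following hold for all $\L$ of side at least $K/h$.\\
(a)
\[
\lambda_b(\L)\asymp|\L|\,h^3e^{-\G/h}.
\]
(b) For every $\theta<\G$, subject to $|\L|\le e^{\theta/h}$,
\[
\E_\boxminus(T_b)\asymp\frac{e^{\G/h}}{h^3|\L|}.
\]
\end{theorem}

\begin{theorem}\label{mix}
For all $\b>\b_c$ and $b>2$, the dynamics in $bRW\cap\Z^2$ with minus boundary conditions has total variation mixing time
\[
\tmix\asymp h^{-1}e^{\G/h}.
\]
\end{theorem}

\noindent{\bf Remarks:}
(1) The exponent $3$ arises as follows. The boundary of the critical droplet fluctuates on scale $\sqrt R$, so there is one distinguishable location per area $R$. Each location has weight of order $e^{-\G/h}$. The top of the barrier has width $\sqrt R$, and the droplet needs a time of order $R^2$ to cross it.\\
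(2) Part (a) has no upper restriction on the volume. In part (b) the range $\theta<\G$ cannot be enlarged, since for $\theta>\G$ the claimed time would be exponentially small. In contrast with \cite{BHS}, no biased initial distribution is needed.\\
(3) Theorem~\ref{mix} gives the order of the time scale in the exponential law of \cite{GMV}.\\
(4) We do not prove that the ratios in these theorems converge. Their limits should involve the mobility of the interface \cite{Sp}.

\subsection{Outline}

Section~\ref{S2} collects the tools. In Section~\ref{S3} we bound the rate from above with a test function, and in Section~\ref{S4} we bound the Dirichlet form from below with a flow. This is the scheme of \cite{BHS}, but our flow lives on contours. Section~\ref{S5} proves the theorems. Appendices~\ref{appA}--\ref{appC} prove the auxiliary results of Section~\ref{S2}. Besides standard facts about the Ising model, we use three published results: the stability of the Wulff shape \cite{DKS}, the Ornstein--Zernike estimates of \cite{CIV}, and \cite[Theorem 1]{GMV}. Each is stated before it is used.

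Constants $c,C>0$ may change from line to line. They never depend on $h$ or $\L$.

\section{Basic ingredients}\label{S2}

\subsection{Monotonicity and Dirichlet eigenvalues}

For finite $V\subset\Z^2$, let $\mu_V^\pm$ be the zero-field Gibbs measures with $\pm$ boundary conditions. Let $\mu^\pm_{V,u}$ be their tilts by $e^{uM}$, where $M=\sum_{x\in V}\s(x)$. The field $h$ corresponds to $u=s$, where
\[
s=\b h/2=1/(2mR).
\]
We run all dynamics with the standard coupling, which is monotone in the initial and boundary conditions. If $\mu$ is the reversible measure, then the Dirichlet form satisfies
$\cE(f)\asymp\sum_x\mu(|f(\s^x)-f(\s)|^2)$. The semigroup is $P_t$ and the inverse spectral gap is $\trel$.

Let $\cG$ be a non-empty increasing set with $\boxminus\notin\cG$, and let $T_\cG$ be its hitting time. The decay rate of $\P_\boxminus(T_\cG>t)$ is
\begin{equation}\label{ray}
\lambda(\cG)=\min\{\cE(\varphi)/\mu(\varphi^2)\colon\varphi|_\cG=0\}.
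\end{equation}
The minimum is attained at $\varphi(\s)=\lim_t\P_\s(T_\cG>t)/\P_\boxminus(T_\cG>t)$, which is decreasing and has maximum $\varphi(\boxminus)=1$. Hence
\begin{equation}\label{tails}
\P_\boxminus(T_\cG>t)\ge e^{-\lambda(\cG)t},\qquad \P_\mu(T_\cG>t)\le e^{-\lambda(\cG)t},
\end{equation}
the second by the spectral theorem. By monotonicity, $\P_\boxminus(T_\cG>t)$ is submultiplicative in $t$.

\subsection{Contours}

Split each dual vertex in two according to the rounding rule, and join the halves by an edge of length zero. This gives a honeycomb lattice $\H$ whose hexagons are the sites of $\Z^2$. Contours are disjoint simple loops in $\H$, and clusters are connected sets of hexagons of equal sign. A \emph{path} is a self-avoiding path in $\H$. We write $|\g|$ for the length, $d(\g)$ for the diameter, $X(\g)$ for the displacement of a path, and $A(\g)$ for the area enclosed by a contour. Contours are oriented counterclockwise.

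For a finite graph $G\subset\H$, let $Z(G)$ be the sum of $e^{-\b\cdot\text{length}}$ over all families of disjoint loops in $G$. For a set of edges $\g$, put
\[
q_G(\g)=e^{-\b|\g|}Z(G\setminus\g)/Z(G),
\]
where all vertices of $\g$ are removed. For edge-disjoint sets, $q_G(\g\cup\g')=q_G(\g)q_{G\setminus\g}(\g')$. If $V$ has a connected complement and $G$ consists of its hexagons, we write $q_V$. This is the $\mu_V^-$-probability that the loops in $\g$ are contours.

Let $g_G$ be the two-point function on $G$ of the dual, high-temperature Ising model, and let $g$ be that of the whole lattice. Then $g_G(x,y)\le g(y-x)\le e^{-\tau(y-x)}$. We use the following standard properties (cf.\ \cite{PV}).
\begin{itemize}
\item[(Q1)] $q_G$ decreases to a limit $q$ as $G\uparrow\H$. In particular, $q(\g\cup\g')\ge q(\g)q(\g')$.
\item[(Q2)] $|\log q_G(\g)-\log q_{G\setminus S}(\g)|\le C\sum_{x\in\g,\,y\in S}e^{-c|x-y|}$.
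\item[(Q3)] The paths in $G$ from $x$ to $y$ have total $q_G$-weight $\asymp g_G(x,y)$. Hence, summing over one segment at a time, the families of disjoint paths or loops that visit prescribed points in a prescribed order have total weight at most $\prod Cg(y-x)$, the product being over consecutive points $x,y$.
\end{itemize}
For (Q1) and (Q2), remove edges one at a time. An edge $e=xy$ satisfies $Z(G)/Z(G-e)=1+e^{-\b|e|}g_{G-e}(x,y)$, and the random-cluster representation gives $0\le g_G(x,y)-g_{G\setminus S}(x,y)\le\sum_{v\in S}g(v-x)$. Property (Q3) is the high-temperature expansion of $g_G$.

By (Q3) and the FKG inequality, for every finite $V$,
\begin{equation}\label{decay}
\mu_V^-(x\text{ lies in a plus cluster of diameter}\ge n)\le Ce^{-cn}.
\end{equation}
We also use the \emph{disagreement coupling}. Gibbs measures whose boundary conditions differ only on a set $S$ can be coupled so that the samples differ only on the plus clusters attached to $S$ in a dominating sample, and likewise with signs reversed. With \eqref{decay} this shows that $|\mu_V^-(\s(x))-\mu_{V'}^-(\s(x))|\le Ce^{-c\operatorname{dist}(x,V\triangle V')}$, and that covariances under $\mu_V^-$ decay exponentially, uniformly in $V$.

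The curve $\partial W$ is analytic, has positive curvature, and is invariant under the counterclockwise quarter turn $x\mapsto x^\perp$. Thus the counterclockwise tangent $v$ at $u\in\partial W$ is the outer normal at $u^\perp$, and $\tau(v)=u^\perp\cdot v$. Write $\tau(\alpha)$ for the $\tau$-length of a curve. Then $\tau(\partial W)=2|W|$, and $W$ minimizes the $\tau$-perimeter at given area. The stability theorem of \cite[Section 2.4]{DKS} says the following. If a simple closed curve $\alpha$ encloses area $A_c$ and has Hausdorff distance $\Delta$ to the nearest translate of $R\,\partial W$, then
\begin{equation}\label{bon}
\tau(\alpha)^2\ge(2|W|R)^2+c\Delta^2 .
\end{equation}

\subsection{Rough estimates on droplets}\label{S2.3}

Put $D=R^{3/4}$. A contour is \emph{large} if its diameter exceeds $D$, and \emph{small} otherwise.

\begin{lemma}\label{field}
If $|V|\le CR^2$ and $|u|\le2s$, then
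\[
\mu_V^-\big(e^{u[M-\mu_V^-(M)]};\ \text{all plus clusters have diameter}\le D\big)\le C .
\]
\end{lemma}

The proof is in Appendix~\ref{appA}. In the rest of this subsection, $V$ lies in a box of side $CR$ and has a connected complement. Put
\[
\mu_0=\mu_V^-,\qquad\rho=e^{s[M-\mu_0(M)]},
\]
so that $\mu_{V,s}^-=\rho\mu_0/\mu_0(\rho)$. Since $sM$ has bounded variance,
\begin{equation}\label{denom}
\mu_0(\rho;\text{ no large contour})\ge c .
\end{equation}

For a large contour $\g$, let $\mu^\g$ be $\mu_0$ conditioned on plus spins along the inside of $\g$ and minus spins along the outside. It is the product of a plus measure and a minus measure. The conditioning event has probability between $\frac12q_V(\g)$ and $q_V(\g)$, because by (Q3) a further loop around $\g$ is unlikely. Let $\cI_\g$ be the event that $\g$ is the only large contour, and put $\rho_\g=\rho e^{-A(\g)/R}$. The disagreement coupling gives $|\mu^\g(M)-\mu_0(M)-2mA(\g)|\le C|\g|$. Applying Lemma~\ref{field} and \eqref{decay} on each side of $\g$, we get
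\begin{equation}\label{one}
\mu^\g(\rho_\g^{\pm2};\cI_\g)\le Ce^{C|\g|/R},\qquad\mu^\g(\cI_\g^c)\le e^{-cD}.
\end{equation}

The \emph{skeleton} of a large contour is the closed polygon obtained by starting at its lexicographically first vertex and passing repeatedly to the first vertex at distance at least $\sqrt R$. Let $S(\g)$ be its $\tau$-length. Define the \emph{energies}
\[
E(\g)=S(\g)-A(\g)/R,\qquad E(\s)=\sum_{\g\text{ large}}S(\g)-A_+(\s)/R\ \ge\sum_{\g\text{ large}}E(\g),
\]
where $A_+$ is the area of the union of the interiors of the large contours. Let $\rad(\g)$ be the $\tau$-perimeter of the convex hull of $\g$, divided by $2|W|$. Then $A\le|W|\rad^2$ and $S\ge2|W|\rad-C\sqrt R$. Hence, for a large contour and fixed $b<2$,
\begin{equation}\label{en}
E(\g)\ge\Phi(\rad(\g))-C\sqrt R,\qquad\text{and}\quad E(\g)\ge cD\ \text{ if }A(\g)\le b^2A_c .
\end{equation}

\begin{lemma}\label{rough}
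For $E_0\le CR$, \ $\mu_0(\rho;E(\s)\ge E_0)\le\exp(-E_0+R^{3/5})$.
\end{lemma}

\begin{proof}
Condition on the spins along a family $\cF$ of large contours. The mean of $M-\mu_0(M)$ is then at most $2mA_++C|\cF|$. By Lemma~\ref{field}, the configurations whose family of large contours is $\cF$ contribute at most $Cq_V(\cF)e^{(A_++C|\cF|)/R}$. If the skeletons have $k$ vertices in total, then $|\cF|\le CRk$ and $\sum S\ge ck\sqrt R$, and there are at most $(CR^2)^k$ choices for them. By (Q3), the total is at most
\[
C\sum_{k\ge0}(CR^2)^k\exp\big(-\max\{E_0,\,ck\sqrt R-CR\}\big)\le e^{-E_0+C\sqrt R\log R}.\qedhere
\]
\end{proof}

Two closed curves are \emph{$\e$-close} if they can be parametrized so as to stay within distance $\e R$.

\begin{lemma}\label{close}
For every $\e>0$ there is an $\e'>0$ with the following property. If $r\in[R,2R]$, $A(\g)\ge|W|r^2-\e'R^2$ and $S(\g)\le2|W|r+\e'R$, then $\g$ is $\e$-close to a translate of $r\,\partial W$.
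\end{lemma}

\begin{proof}
Let $\e'\to0$ and $R\to\infty$. The skeletons, scaled by $1/r$, converge along subsequences to a closed curve of $\tau$-length at most $2|W|$ whose convex hull has area at least $|W|$. This hull is a translate of $W$. By strict convexity the curve visits all of its boundary, and by the length bound it goes round exactly once.
\end{proof}

\begin{lemma}\label{flip}
Suppose that all contours of $\s$ have area at most $A_c+R^{3/2}$, and that $\s^x$ has a contour touching the hexagon $x$ with $\rad\ge R$. Then $E(\s)\ge|W|R-C\sqrt R$. Moreover, there is a $c_0>0$ such that, if $E(\s)\le|W|R+c_0D$, then $\s$ has exactly one large contour and all contours of $\s^x$ have $\rad\le R+CD$.
\end{lemma}

\begin{proof}
At most three contours of $\s$ touch the hexagon. The perimeter of the convex hull is subadditive over connected unions. Hence every new contour has $\rad\le R\sum a_i+CD$, where $a_1R\ge a_2R\ge\dots$ are the radii of the large contours among these three. In particular, $\sum a_i\ge1-CD/R$ and $a_1\ge\frac14$.

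The $i$-th of them has energy at least $|W|R\,e(a_i)-C\sqrt R$, where $e(a)=2a-\min(a^2,1)\ge a$. With $y=\sum_{i\ge2}a_i$,
\[
\sum e(a_i)\ge1-(1-a_1)_+^2+y\ge1+y/8-C(D/R)^2 .
\]
The last step uses $(1-a_1)_+\le\min(\frac34,y+CD/R)$, separately for $y\le\frac14$ and $y>\frac14$. Now $D^2/R=\sqrt R$, and $y\ge cD/R$ unless $y=0$. Any other large contour adds at least $cD$ by \eqref{en}. Finally, $e(a_1)\ge2a_1-1$ gives the bound on the radius.
\end{proof}

\subsection{Renewal structure}

For $t_0\in\partial W$, let $\cY=\{x\colon t_0\cdot x\ge\kappa|x|\}$. A dual vertex $y$ visited once by a path is a \emph{cone point} if the part of the path before $y$ lies in $y-\cY$ and the part after $y$ lies in $y+\cY$. A path is \emph{confined} if both of its ends are cone points. Confined paths are taken to begin and end with edges of length one. After translation they can be concatenated freely. In the following sums, paths are counted up to translation.

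\begin{proposition}\label{ren}
There are $\kappa,\nu,C>0$ such that for every $t_0\in\partial W$ there is a strictly positive function $p$ on confined paths with the following properties.
\begin{itemize}
\item[(R1)] For confined $\g$, the sum of $p(\o_1)\cdots p(\o_k)$ over all decompositions of $\g$ into confined paths lies between $q(\g)/C$ and $q(\g)$.
\item[(R2)] $\sum p(\o)e^{t_0\cdot X(\o)+\nu d(\o)}\le C$. The same bound holds for $q$, summed over all paths without interior cone points.
\item[(R3)] For $t\in\partial W$ with $|t-t_0|\le\nu/2$, \ $p_t(\o)=p(\o)e^{t\cdot X(\o)}$ is a probability distribution. Its mean displacement $v(t)$ is a non-zero outer normal to $W$ at $t$.
\item[(R4)] For $l=1,2$ there are confined paths $\o_l^-,\o_l^+$ with $X(\o_l^+)-X(\o_l^-)=e_l$, the $l$-th unit vector.
\end{itemize}
\end{proposition}

The proof is in Appendix~\ref{appB}. We fix points $u_1,\dots,u_N$, equally spaced counterclockwise on $\partial W$, with $N$ a large constant. The part of a contour that corresponds to the arc from $u_i$ to $u_{i+1}$ will be decomposed with $t_0=u_i^\perp$.

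\subsection{Two relaxation times}

The following lemmas are proved in Appendix~\ref{appC}.

\begin{lemma}\label{strip}
Let $U$ be any subset of a ball of radius $n$, let the field $u$ satisfy $|u|n^2\le1$, and let $\ell$ be a line. Suppose that, at distance more than $\e n$ from $\ell$, the boundary condition is plus on one side of $\ell$ and minus on the other. Then $\trel\le C_\e e^{C\e n}$, with $C$ independent of $\e$.
\end{lemma}

\begin{lemma}\label{disc}
For small $\d>0$, the dynamics with field $h$ in $(1+\d)RW\cap\Z^2$ with minus boundary conditions has $\trel\le e^{C\d R}$ for small $h$, with $C$ independent of $\d$.
\end{lemma}

\section{Upper bound on the nucleation rate}\label{S3}

\subsection{Estimate of the weight of critical droplets}

\begin{proposition}\label{crit}
For every $C_0$ there is an $\e>0$ such that, for every point $o$,
\[
\sum_\g q(\g)\,e^{[A(\g)+C_0|\g|]/R}\le CR\,e^{-|W|R}.
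\]
The sum is over the contours that are $\e$-close to $o+R\,\partial W$ and have $|A(\g)-A_c|\le C_0R^{3/2}$.
\end{proposition}

\begin{proof}
We choose $N$ large and then $\e$ small. The area is absorbed into a tilt that varies along the contour, as in the work of Dobrushin and Hryniv \cite{DH}. There are five steps.

\step{1.\ Arcs and connectors.}
Let $\ell_i$ be the line through $o$ and $o+Ru_i$, and let $\ell_i'$ be its translate by a distance $R^{1/4}$ in the direction of travel. As $\g$ passes $o+Ru_i$, let $a_i$ be its first vertex beyond $\ell_i$ and $a_i'$ its last vertex before $\ell_i'$. The part from $a_i$ to $a_i'$ is the $i$-th \emph{connector}, and has diameter at most $C\e R$. The part from $a_i'$ to $a_{i+1}$ is the $i$-th \emph{arc}, and has diameter at most $CR/N$.

The arcs are at mutual distance at least $R^{1/4}-2$. By (Q2), $q(\g)$ is at most a constant times the product of the weights of the arcs, times the weight of the connectors in the complement of the arcs. The latter will be summed with (Q3).

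Cut each arc at its first and last interior cone points. By (Q2) this costs a constant, since the parts lie in opposite cones. Expand the middle part by (R1). We call the resulting paths, and the connectors, \emph{pieces}. Piece $j$ has initial point $y_j$, displacement $X_j$ and diameter $d_j$.

Let $\bar\g$ be the polygon with vertices $y_j$, and let $A(\bar\g)$ be the integral of its winding number. From $a_i$ to $a_{i+1}$ it consists of at most three segments and a line that is monotone in the direction $u_i^\perp$. Any point lies in the convex hulls of at most two of these $N$ parts, and the polygon $a_1\dots a_N$ is simple. So the winding number of $\bar\g$ is bounded by an absolute constant. It equals that of $\g$ outside the convex hulls of the pieces. Therefore
\begin{equation}\label{poly}
|A(\g)-A(\bar\g)|+|\g|\le C\sum_jd_j^2,\qquad C\text{ independent of }N .
\end{equation}

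\step{2.\ A comparison curve.}
Fix $a_1,\dots,a_N$. Join $a_i$ to $a_{i+1}$ by a short counterclockwise arc of a translate $o_i+r\,\partial W$, with the same $r$ for all $i$. This gives a simple closed curve $\alpha$. After scaling by $R$, its area is a smooth function of $r$ and the $a_i$, with non-zero derivative in $r$. It equals $A_c$ if $r=R$ and all $a_i$ lie on one translate of $R\,\partial W$. By the implicit function theorem we can choose $r$ close to $R$ such that $\alpha$ has area $A_c$, and then
\begin{equation}\label{rR}
|r-R|\le C\Delta,
\end{equation}
with $\Delta$ as in \eqref{bon}.

Near $u_i$, the curve $\partial W$ is a graph of slope at most $2$ over one of the axes, say the first. Let $u(x)$ be the point of this graph with the same first coordinate as $(x-o_i)/r$, and put $t(x)=u(x)^\perp$. We use this definition in a vertical strip of width $CR/N$ containing the $i$-th connector and arc, and continue $t$ as a constant on each side. Then $t(x)$ lies in $\partial W$, is within $\nu/2$ of $u_i^\perp$, depends only on the first coordinate, and is $(C/R)$-Lipschitz. In the strip its curl is $1/r$, and along the $i$-th arc of $\alpha$ we have $t\cdot dx=\tau(dx)$.

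Apply Stokes' theorem between $\bar\g$ and $\alpha$ for each $i$, and use \eqref{poly}. This gives
\[
\frac{A(\g)-A_c}r+\frac{C_0|\g|}R\le-\tau(\alpha)+\sum_j\Big[t(y_j)\cdot X_j+\frac{C_1d_j^2}R\Big],
\]
with $C_1$ independent of $N$. Replacing $r$ by $R$ on the left costs at most $C\Delta/\sqrt R$, by \eqref{rR}. By \eqref{bon},
\begin{equation}\label{cal}
e^{[A(\g)+C_0|\g|]/R}\le Ce^{-|W|R-c\Delta^2/R}\prod_je^{t(y_j)\cdot X_j+C_1d_j^2/R}.
\end{equation}
We attach each factor of the product to the weight of its piece.

\step{3.\ Sum over an arc.}
We claim that the sum over the arcs from $a_i'$ to $a_{i+1}$ is at most $C/\sqrt R$. Take $N$ so large that $C_1d_j/R\le\nu/4$. By (R2), the two end pieces have summable weights with exponential tails, and arcs without interior cone points are negligible.

By (R2) and (R3), a middle piece starting at any given point has total weight $1+O(1/R)$. There are at most $CR$ such pieces, so normalizing costs a constant. We obtain a Markov chain whose steps lie in $\cY$, have uniform exponential tails, and have a law that depends only on the first coordinate. That coordinate has a drift bounded away from zero. It suffices to bound the expected number of visits to a point at distance at least $cR$. Visits during the first $c'R$ steps have exponentially small probability, if $c'$ is small.

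By (R4), each step can be generated so that, with a fixed probability, it is a fair choice between $\o_2^-$ and $\o_2^+$. These choices do not affect the first coordinate. Up to exponentially small probability, at least $c''R$ of them occur in the first $c'R$ steps. Given everything except their outcomes, the second coordinate at a later step then takes any given value with probability at most $C/\sqrt R$. The first coordinate takes any given value a bounded expected number of times. This proves the claim.

\step{4.\ Sum over a connector.}
We claim that the sum over the connectors starting at $a_i$, including the sum over $a_i'$, is bounded. Put $t=t(a_i)$ and $\psi(x)=\tau(x)-t\cdot x$. By \cite[Theorems A and B]{CIV},
\[
g(x)e^{t\cdot x}\le C|x|^{-1/2}e^{-\psi(x)},\qquad\psi(x)\ge c\operatorname{dist}(x,\mathbb R_+v(t))^2/|x| .
\]
The line $\ell_i'$ is transversal to $v(t)$, so these terms have a bounded sum along it. By (Q3), this deals with connectors of diameter $d\le\sqrt R$.

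Let $\mathbf n$ be the unit normal to $\ell_i$ with $\mathbf n\cdot v(t)>0$. For small $c'$ we have $\psi(x)+c'\mathbf n\cdot x\ge c|x|$. A connector with $d>\sqrt R$ visits a point $w$ with $|w-a_i|\ge d/2$, and
\[
\psi(w-a_i)+\psi(a_i'-w)\ge cd-CR^{1/4}.
\]
Since $d\le C\e R$, this dominates $C_1d^2/R$. By (Q3), these connectors are negligible.

\step{5.\ Sum over the $a_i$.}
If $\Delta\le k\sqrt R$, then all $a_i$ are within $(k+1)\sqrt R$ of $o'+R\,\partial W$, for one of at most $CR$ points $o'\in\sqrt R\,\Z^2$. Given $o'$, each $a_i$ has at most $Ck\sqrt R$ positions along $\ell_i$. By \eqref{cal} and Steps 3--4, the total is at most
\[
Ce^{-|W|R}\sum_{k\ge1}R\,(k\sqrt R)^NR^{-N/2}e^{-c(k-1)^2}\le CR\,e^{-|W|R}.\qedhere
\]
\end{proof}

\subsection{The test function}

\begin{proposition}\label{upper}
In the setting of Theorem~\ref{main}, $\lambda_b(\L)\le C|\L|R^{-3}e^{-|W|R}$.
\end{proposition}

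\begin{proof}
Let $\chi$ equal $1$ on $[0,A_c]$, equal $0$ beyond $A_c+R^{3/2}$, and be linear in between. Choose $K_0$ such that $d(\g)>K_0R$ implies $\rad(\g)\ge2R$. Put $\varphi(\s)=\prod_\g\chi(A(\g))$ if all plus clusters have diameter at most $K_0R$, the product being over all contours, and $\varphi(\s)=0$ otherwise. Then $\varphi$ vanishes on $\cD_b$.

\step{1.\ Localization.}
Cover $\L$ by $C|\L|/R^2$ boxes of side $R$. For one such box $B$, condition on the plus clusters that meet the complement of the concentric box of side $10K_0R$. We may assume that they have diameter at most $K_0R$, since otherwise $\varphi=0$. The remaining spins have law $\mu_{V,s}^-$, with $V$ as in Section~\ref{S2.3}, and the conditioned clusters contribute a common factor to $\varphi$. If $\varphi(\s)>0$ and $x\in B$, then the contours touching $x$ are at distance at least $R$ from $V^c$. By \eqref{ray} and \eqref{denom}, it suffices to prove that
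\begin{equation}\label{loc}
\sum_{x\in B}\mu_0\big(\rho\,[\varphi(\s)-\varphi(\s^x)]_+^2\big)\le CR^{-1}e^{-|W|R},
\end{equation}
where $\varphi$ now refers to the configuration in $V$.

\step{2.\ Reduction to one droplet.}
The weights of $\s$ and $\s^x$ are comparable. By Lemma~\ref{rough} we may discard the pairs in which either has energy above $|W|R+c_1D$, for any fixed $c_1>0$. Consider a remaining pair with $\varphi(\s)>\varphi(\s^x)$. Then $\s^x$ has a new contour $\g'$ with $\rad(\g')\ge R$, so Lemma~\ref{flip} applies. It shows that $\s$ has a single large contour $\g$, and that all radii in $\s^x$ are at most $R+CD$. By \eqref{en}, $E(\g')\ge|W|R-C\sqrt R$, and a second large contour in $\s^x$ would add $cD$. For small $c_1$, therefore, $\g'$ is the only one.

Let $a(\s,x)$ be the total area of the small contours of $\s$ that touch $x$. Modulo $2$, the sum $\g+\g'$ is the sum of the hexagon $x$ and the small contours touching it in $\s$ and $\s^x$. Hence
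\[
|A(\g)-A(\g')|\le1+a(\s,x)+a(\s^x,x)\le CR^{3/2}.
\]
It follows that both areas are within $CR^{3/2}$ of $A_c$. By Lemma~\ref{close}, both contours are $\e$-close to one of boundedly many translates of $R\,\partial W$.

\step{3.\ Conclusion.}
By \eqref{decay}, $a(\s,x)$ has a bounded fourth moment under $\mu^\g$. By (Q2), $q_V(\g)\le2q(\g)$. At most $C|\g|$ sites touch $\g$. Using Cauchy--Schwarz and \eqref{one}, we bound the remaining part of \eqref{loc} by
\[
CR^{-3}\sum_\g|\g|\,q(\g)\,e^{[A(\g)+C|\g|]/R},
\]
the sum being over the contours just described. Since $|\g|\le Re^{|\g|/R}$, Proposition~\ref{crit} gives \eqref{loc}.
\end{proof}

\section{Lower bound on the Dirichlet form}\label{S4}

\subsection{A flow of contours}

Fix small $\d,\d'>0$. Let $r\in[\d R,R/\d]$, and let $o$ be uniform on $\d'RW\cap\Z^2$. We construct a random contour $\g^r$ near $o+r\,\partial W$, and transform it into a contour $\hat\g^r$ by at most $CR^{3/2}$ \emph{moves}. A move goes from a pair $(\g,z)$ to a pair $(\g',z')$, where the \emph{marks} $z\in\g$ and $z'\in\g'$ record where it takes place.

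All contours are concatenations of confined \emph{pieces}, and marks are endpoints of pieces. Within distance $\sqrt R$ of a mark, the pieces belong to at most two consecutive values of $i$. For $N$ large they are therefore confined with respect to a common cone $\cY_i'=\{x\colon u_i^\perp\cdot x\ge\kappa|x|/2\}$.

Given $c_1,K_1>0$, a move is \emph{$(n,\e)$-regular} if
\begin{itemize}
\item $\g\triangle\g'$ and $z'$ lie within distance $c_1n$ of $z$;
\item the pieces of $\g$ that have diameter at least $\e n$ and come within distance $K_1n$ of $z$ have total diameter at most $c_1n$.
\end{itemize}
Put
\[
\Theta(r)=\exp\big(\Phi(r)+C|r-R|/\sqrt R\,\big).
\]

\begin{proposition}\label{flow}
The construction can be carried out so that the following hold, with constants independent of $r$.
\begin{itemize}
\item[(F1)] All contours have length at most $CR$ and lie within $C\sqrt R$ of $o+r\,\partial W$. For some constant $B$, the contour $\g^r$ surrounds $o+(r-B\sqrt R)W$ and lies in $o+(r+B\sqrt R)W$, while $\hat\g^r$ surrounds $o+(r+(B+2)\sqrt R)W$.
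\item[(F2)] For all $\g$ and $z$,
\begin{align*}
\P(\g^r=\g)&\le CR^{-1}\,\Theta(r)\,q(\g)e^{A(\g)/R},\\
\E\,\#\{\text{moves from or to }(\g,z)\}&\le CR^{-1/2}\,\Theta(r)\,q(\g)e^{A(\g)/R}.
\end{align*}
\item[(F3)] For $n\le\log^2R$, the expected number of moves that are not $(n,\e)$-regular is at most $C_\e R^{3/2}e^{-cn}$. Here $c>0$ depends on $c_1$ and $K_1$, but not on $\e$.
\end{itemize}
\end{proposition}

\begin{proof}
There are six steps.

\step{1.\ Independent pieces.}
For each $i$, the equation $\dot x=v(x^\perp/r)$, started at $ru_i$, defines a counterclockwise motion along $r\,\partial W$. Let $x_j$ be its position at time $j$, and put $t_j=x_j^\perp/r$. Then $x_{j+1}-x_j=v(t_j)+O(1/R)$. Let $\bar L_i\asymp R$ be the time at which it reaches $ru_{i+1}$.

Choose an integer $L_i$ uniformly in $[\bar L_i-\sqrt R,\bar L_i]$. Choose a \emph{junction} $w_i$ uniformly among the dual vertices within $\sqrt R$ of $o+ru_i$. The $i$-th arc starts at $w_i$ and consists of independent pieces with laws $p_{t_j}$, $0\le j<L_i$.

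Fix $\e_0>0$ such that $p_{t_j}(\o_l^\pm)\ge5\e_0$. We generate each piece as follows. For $l=1,2$, with probability $2\e_0$ it is a \emph{coin of type $l$}. A coin equals $\o_l^+$ (heads) or $\o_l^-$ (tails) with equal probability. Otherwise the piece is \emph{frozen}, and is drawn from the remainder of $p_{t_j}$. Each $\o_l^\pm$ also occurs as a frozen piece with probability at least $\e_0$. The \emph{data} consist of everything chosen so far except the outcomes of the coins.

Write $x\wedge y=x^\perp\cdot y$, and let $\xi_j=\sum_{k<j}[X_k-v(t_k)]$ within each arc. Both $\xi_j$ and $\sum_{k<j}\xi_k\wedge(\xi_{k+1}-\xi_k)$ are martingales, with variances $O(R)$ and $O(R^2)$. So, for a large constant $B_0$, the following hold in all arcs with probability at least $\frac12$:
\begin{equation}\label{good}
\max_j|\xi_j|\le B_0\sqrt R,\qquad\Big|\sum_j\xi_j\wedge(\xi_{j+1}-\xi_j)\Big|\le B_0R,\qquad\sum_jd_j^2\le B_0R,
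\end{equation}
and there are $n_l\ge cR$ coins of type $l$, of which $n_l/2+O(\sqrt R)$ show heads. We condition on this event. It is independent of $o$, and the conditioning multiplies probabilities by at most $2$.

\step{2.\ Closing the contour.}
To \emph{add $e_l$ to an arc} means to turn a uniformly chosen tail of type $l$ in that arc into a head. Adding $-e_l$ is the reverse operation. Arc $i$ ends within $C\sqrt R$ of $w_{i+1}$, and by $O(\sqrt R)$ such operations we make it end at $w_{i+1}$. This defines $\g^r$.

Each arc stays within $C\sqrt R$ of its part of $o+r\,\partial W$, and consecutive arcs lie in opposite cones at their junction. So $\g^r$ is a contour, and it satisfies (F1) for some $B$. After $O(\sqrt R)$ further changes of bounded pieces we still have a contour of length at most $CR$ within $C\sqrt R$ of $o+r\,\partial W$, provided the curve is closed.

\step{3.\ Rounds.}
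Let $\eta_i$ be a lattice point nearest to $B'\sqrt R\,u_i$, with $B'$ a large constant. We shall move $w_i$ to $w_i+\eta_i$. For each $e\in\{\pm e_1,\pm e_2\}$ and each integer $k\ge1$, the set $\{i\colon\eta_i\cdot e\ge k\}$ is a proper subset of the cycle $\Z/N\Z$. For each of its maximal intervals $\{i+1,\dots,i'\}$ we perform one \emph{round}: we add $e$ to arc $i$ and $-e$ to arc $i'\ne i$. If $j$ and $j'$ are the two coins that are turned, then the stretch between them is translated by $e$ and the rest stays in place. There are $O(\sqrt R)$ rounds.

During the rounds, all coins of a given type in a given arc are turned in the same direction. Hence each point of arc $i$ is displaced in total by $\eta_i+O(B'\sqrt R/N)$. For $N$ and $B'$ large, the final contour $\hat\g^r$ satisfies (F1).

We split a round into moves. Say $e=e_l$, the other case being symmetric. The \emph{carriers} are the frozen pieces between $j$ and $j'$ that equal $\o_l^+$. For a carrier $k$, consider the state in which coin $j$ has been turned, coin $j'$ has not, and piece $k$ is replaced by $\o_l^-$. In this state only the stretch between $j$ and $k$ is translated. Its mark is the initial point of piece $k$. The round passes through these states in the order of the carriers. Its first and last states are marked at the pieces $j$ and $j'$. Each move thus changes the contour only between two successive marked pieces.

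\step{4.\ The area.}
We claim that in every state, with the sum running over all pieces,
\begin{equation}\label{area}
\exp\Big(\sum_jt_j\cdot X_j\Big)\le C\,\Theta(r)\,e^{A(\g)/R}.
\end{equation}
Number the pieces cyclically, let $o+y_j$ be their initial points, and put $\langle a,a'\rangle=\sum_ja_j\wedge(a'_{j+1}-a'_j)$. Then $\sum t_j\cdot X_j=\langle x,y\rangle/r$. Moreover,
\[
\langle x,x\rangle=2|W|r^2+O(R),\qquad\langle y,y\rangle=2A(\g)+O(R).
\]
Within an arc, $y_j-x_j$ equals the original $\xi_j$ plus a sequence whose supremum and total variation are $O(\sqrt R)$. Summation by parts and \eqref{good} give
\[
\langle y-x,y-x\rangle=O(R),\qquad\langle y,x\rangle-\langle x,y\rangle=\sum_j(x_{j+1}-x_j)\wedge X_j=O(R).
\]
Hence $\sum t_j\cdot X_j=A(\g)/r+|W|r+O(1)$. Since $A(\g)=|W|r^2+O(R^{3/2})$, this proves \eqref{area}.

\step{5.\ Proof of (F2).}
Consider a fixed stage, namely the start of a round, its end, or the moment at which only its first coin has been turned. The numbers of heads at that stage are determined by the data. Before the conditioning in Step 1, the heads are uniformly placed given the data, because turning a uniformly chosen coin preserves uniformity. On the event of Step 1 their number is $n_l/2+O(\sqrt R)$. By Stirling's formula, each placement has probability at most $C\sqrt R\,2^{-n_l}$. There are $2N$ such factors.

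Sum over which pieces are coins. A given choice of $o$, the junctions, the $L_i$ and the pieces $\o_j$ then has probability at most
\begin{equation}\label{state}
C\,R^{-2}\cdot R^{-N}\cdot R^{-N/2}\cdot R^{N}\prod_jp_{t_j}(\o_j).
\end{equation}
For each fixed $k$, the same bound holds for the state with carrier $k$. Indeed, the junctions have been shifted deterministically, and the replacement of one piece costs a constant.

Now fix $\g$. There are at most $CR$ possible centers $o$. Given $o$, the $i$-th junction is a point of $\g$ within $C\sqrt R$ of $o+ru_i$ that is locally a cone point for $\cY_i'$, and there are at most $C\sqrt R$ of these. Given the junctions, we sum \eqref{state} over all decompositions into pieces, using \eqref{area}, (R1) and (Q1). The total is at most
\[
C\,R\cdot R^{N/2}\cdot R^{-2-N/2}\;\Theta(r)\,q(\g)e^{A(\g)/R}.
\]
This is the first bound in (F2). Given the decomposition, the mark $z$ determines $k$. So the same expression bounds the expected number of visits to $(\g,z)$ in one round. Summing over the rounds gives the second bound.

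\step{6.\ Proof of (F3).}
Coins have bounded size, so it suffices to consider the independent pieces of Step 1. Fix a round and the index of the marked piece. There are $CR^{3/2}$ choices. The total diameter of the pieces up to the next carrier has an exponential tail. The pieces within distance $K_1n$ of the mark are among the $Cn$ nearest indices. By (R2) and Chebyshev's inequality, the second condition of regularity therefore fails with probability at most
\[
e^{-\nu c_1n/4}\big(1+Ce^{-\nu\e n/4}\big)^{Cn}\le C_\e e^{-\nu c_1n/4}.\qedhere
\]
\end{proof}

Summing the first bound of (F2) gives
\begin{equation}\label{mass}
\sum_{\g\colon\P(\g^r=\g)>0}q(\g)e^{A(\g)/R}\ge e^{-\Phi(r)-C\sqrt R}.
\end{equation}

\subsection{From moves to spin flips}

For the rest of Section~\ref{S4}, let $\d'\ll\d$ and
\[
V=(1+\d)RW\cap\Z^2,\qquad\mu=\mu^-_{V,s},\qquad r\le r_+=(1+\d-2\d')R .
\]
By Lemmas~\ref{field}--\ref{rough} and \eqref{en}, $1\le\mu_0(\rho)\le C$. Hence $\mu\asymp\rho\mu_0$. For a function $f$ of the spins in $V$, write $F(\g)=\mu^\g(f)$.

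\begin{lemma}\label{cost}
For every $f$ with values in $[0,1]$,
\[
\E|F(\hat\g^r)-F(\g^r)|\le C\sqrt{R\,\Theta(r)\,\cE(f)}+R^{-2}.
\]
\end{lemma}

\begin{proof}
We realize each move by resampling a random region of size $n$. The size will have an exponential tail, while the relaxation time of the region will be only $e^{C\e n}$.

For each $i$, let $Q=\{x\colon|u_i^\perp\cdot x|\le1,\ |u_i\cdot x|\le K_2\}$. Take $K_2$ so large that $\pm\cY_i'$ leave $Q$ through the middle halves of the sides $u_i^\perp\cdot x=\pm1$. Choose $K_1$ such that $3Q$ lies in the ball of radius $K_1$. Then choose $c_1$ small, and finally $\e$ small. Constants without the subscript $\e$ do not depend on $\e$.

\step{1.\ Resampling operators.}
An \emph{$n$-frame near $z$} is a pair $\pi=(Q',\ell)$. Here $Q'=z_0+kQ$, for some $i$, an integer $k\in[n,2n]$ and a dual vertex $z_0$ within distance $n$ of $z$. The line $\ell$ is oriented and passes through two dual vertices of $z_0+3nQ$. The number of frames near $z$ is polynomial in $n$.

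Call a spin \emph{wrong} if it is minus and on the left of $\ell$, or plus and on the right. Reveal the spins outside $Q'$. From each wrong spin outside $Q'$ that is adjacent to $Q'$ and at distance at least $C_2\e n$ from $\ell$, reveal the cluster that it has inside $Q'$, together with the boundary of that cluster. Here $C_2$ is a large constant. The frame \emph{succeeds} if all these clusters have diameter at most $\e n$.

In that case the unrevealed set $U$ contains $z_0+\frac n2Q$, and it is determined by the spins outside $U$. Its boundary carries no wrong spin at distance more than $(C_2+2)\e n$ from $\ell$. So Lemma~\ref{strip} applies to $U$ when $n\le\log^2R$. Let $f_\pi$ be the $\mu$-average of $f$ over the spins in $U$, and put
\[
\Psi_{z,n}=\sum_{\pi\text{ near }z}1_{\{\pi\text{ succeeds}\}}\,|f-f_\pi|^2 .
\]
The Poincar\'e inequality in $U$ gives
\begin{equation}\label{psi}
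\sum_z\mu(\Psi_{z,n})\le C_\e e^{C\e n}\,\cE(f).
\end{equation}

\step{2.\ Finding a successful frame.}
For each move $(\g,z)\to(\g',z')$, sample $\s\sim\mu^\g$ and $\s'\sim\mu^{\g'}$. On each side of the contour use the disagreement coupling, with $S$ the smallest ball around $z$ that contains all sites touching $\g\triangle\g'$. Suppose that the move is $(n,\e)$-regular. Changing the boundary condition on $S$ alters probabilities by a factor at most $e^{Cc_1n}$. By \eqref{decay}, with probability at least $1-Ce^{-cn}$,
\begin{equation}\label{agree}
\s=\s'\quad\text{outside }z+\tfrac n2Q .
\end{equation}

Consider the minus clusters of $\s$ inside $\g$ and the plus clusters outside $\g$. Keep those that have diameter at least $\e n$ and come within distance $K_1n$ of $z$. If their total diameter exceeds $c_1n$, then this is already so for at most $1+c_1/\e$ of them. Exploring these one after another and using \eqref{decay}, we see that this has probability at most $(Cn)^{C/\e}e^{-cn}\le C_\e e^{-cn/2}$.

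Suppose that it does not happen. A set of diameter $d\ge1$ comes within distance $3$ of $z+k\,\partial Q$ for at most $Cd$ integers $k$. Since $c_1$ is small, there is a $k\in[n,2n]$ for which none of these clusters, and no piece of diameter at least $\e n$, does so. By cone confinement, $\g$ then comes near $z+k\,\partial Q$ only within distance $C\e n$ of two points, on opposite sides of the rectangle. Let $\ell$ be the line through these points, oriented like $\g$. Away from them, the boundary of the rectangle is inside $\g$ on the left of $\ell$ and outside $\g$ on the right. So this frame succeeds for $\s$.

Under \eqref{agree} it also succeeds for $\s'$, with the same $U$ and the same value of $f_\pi$. Hence
\begin{equation}\label{split}
|f(\s)-f(\s')|\le\Psi_{z,n}(\s)^{1/2}+\Psi_{z',n}(\s')^{1/2}.
\end{equation}
Let $\mathsf n$ be the smallest $n\ge n_0(\e)$ for which \eqref{split} holds. With (F3) we have shown that, for $n\le\log^2R$, the expected number of moves with $\mathsf n\ge n$ is at most $C_\e R^{3/2}e^{-cn}$.

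\step{3.\ Summation.}
The quantity to be estimated is at most $\E\sum|f(\s)-f(\s')|$, the sum being over all moves. The moves with $\mathsf n>\log^2R$, $\s\notin\cI_\g$ or $\s'\notin\cI_{\g'}$ contribute at most $R^{-2}$. For the sum over the other moves, H\"older's inequality gives
\[
\E\sum1_{\{\mathsf n=n\}}\Psi_{z,n}(\s)^{1/2}
\le\Big(\E\sum\rho_\g\Psi_{z,n}\Big)^{1/2}\Big(\E\sum\rho_\g^{-2}\Big)^{1/4}\Big(\E\sum1_{\{\mathsf n=n\}}\Big)^{1/4}.
\]
By \eqref{one} and Step 2, the product of the last two factors is at most $C_\e R^{3/4}e^{-cn}$. The events $\cI_\g$ are disjoint, and $q(\g)\mu^\g\le2\mu_0$. So (F2) and \eqref{psi} give
\[
\E\sum\rho_\g\Psi_{z,n}\le CR^{-1/2}\Theta(r)\sum_z\mu_0(\rho\,\Psi_{z,n})\le C_\e e^{C\e n}R^{-1/2}\Theta(r)\,\cE(f).
\]
The terms with $\s'$ are treated in the same way. For small $\e$ the sum over $n$ converges.
\end{proof}

\subsection{Ordering of droplets}

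The law of $\hat\g^r$ is not that of $\g^{r+\sqrt R}$. The following lemma makes this irrelevant.

\begin{lemma}\label{order}
Let $f=P_tf_0$, where $t=R^{1/4}$ and $f_0$ is increasing with values in $[0,1]$. If a contour $\g$ surrounds a large contour $\g'$ at distance at least $c\sqrt R$, then $F(\g')\le F(\g)+R^{-2}$.
\end{lemma}

\begin{proof}
Let $S'$ be the set of sites along the inside of $\g'$, and $S$ the set along the outside of $\g$. By the FKG inequality,
\[
\mu^{\g'}(f\mid\s\equiv-1\text{ on }S)\le\mu^\g(f\mid\s\equiv+1\text{ on }S').
\]
We show that the conditioning on the right has an effect $o(R^{-2})$. The argument does not use the sign of the field, so it applies to the left side as well, with all balls intersected with $V$.

Couple $\s_0\sim\mu^\g$ with a conditioned sample $\s_0'\ge\s_0$. Except with probability $e^{-ct}$, they agree at distance more than $t$ from $S'$. By finite speed of propagation, with an error of the same order, $\s_t$ and $\s_t'$ agree at distance more than $Ct$ from $S'$.

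Let $x$ be one of the remaining sites. Let $B$ be the ball of radius $C't$ around $x$, with $C'$ large. It lies inside $\g$. By the same two arguments, $\P(\s_t(x)\ne\s_t'(x))$ is at most $e^{-ct}$ plus the probability of a disagreement at $(x,t)$ between two copies of the dynamics in $B$ with plus boundary conditions, started from $\mu_B^+$ and from all plus. Since $s|B|\le1$, we may replace $\mu_B^+$ by the invariant measure $\mu^+_{B,s}$ at the cost of a constant factor. The disagreement probability is then half the difference of the two mean spins.

Let $B_n$ be the ball of radius $n=C''\log R$ around $x$. The upper copy is dominated by the dynamics in $B_n$ with plus boundary conditions, which has $\trel=R^{o(1)}$ by Lemma~\ref{strip}. So the difference of the means is at most
\[
\mu^+_{B_n,s}(\s(x))-\mu^+_{B,s}(\s(x))+e^{Cn^2-t/\trel}\le Ce^{-cn}.
\]
Take $C''$ large and sum over $x$.
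\end{proof}

\subsection{Estimate of the Dirichlet form}

Let $\nu_r=\E\,\mu^{\g^r}$ be the law of the spins around the random droplet. By \eqref{one}, the event $\cI_\g\cap\{\rho_\g\ge1/R\}$ has $\mu^\g$-probability $1-o(1)$. So (F2) gives, for every event $\mathcal A$,
\begin{equation}\label{dens}
\nu_r(\mathcal A)\le e^{\Phi(r)+o(R)}\mu(\mathcal A)+o(1).
\end{equation}
Put $r_k=r_+-k\sqrt R$, and let $r_-$ be the first of these radii below $R/2$.

\begin{proposition}\label{lower}
Let $f_0$ be increasing with values in $[0,1]$, and let $f=P_{R^{1/4}}f_0$. If $\nu_{r_+}(f)-\nu_{r_-}(f)\ge\frac12$, then $\cE(f_0)\ge cR^{-1}e^{-|W|R}$.
\end{proposition}

\begin{proof}
Use the same center $o$ for all radii. By (F1), $\hat\g^{r_k}$ surrounds $\g^{r_{k-1}}$ at distance at least $c\sqrt R$. Lemmas~\ref{cost}--\ref{order} give
\[
\nu_{r_{k-1}}(f)-\nu_{r_k}(f)\le C\sqrt{R\,\Theta(r_k)\,\cE(f)}+2R^{-2}.
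\]
With $a=(r_k-R)/\sqrt R$ we have $\Theta(r_k)=e^{|W|R-|W|a^2+C|a|}$, and so $\sum_k\Theta(r_k)^{1/2}\le Ce^{|W|R/2}$. Sum over $k$ and use $\cE(f)\le\cE(f_0)$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{mix}}\label{S5}

\subsection{Creating a droplet that persists}

We keep the setting of Section~\ref{S4}, and fix $\theta<\G$. Put $t_0=R^3\trel(V)$ and $t_1=e^{\d'R/4}$. By Lemma~\ref{disc} we can choose $\d$, and then $\d'$, so small that
\begin{equation}\label{times}
t_0+t_1\le\min\big\{e^{|W|R/8},\,e^{(\G-\theta)/(2h)}\big\}.
\end{equation}
At time $t_0$ the dynamics in $V$ is within $e^{-R^2}$ of $\mu$ in total variation.

Let $\mathcal S$ be the increasing event that some contour surrounds a translate of $RW$. Let $\cG$ be the increasing set of configurations from which the dynamics in $V$ stays in $\mathcal S$ during $[0,t_1]$ with probability at least $\frac12$.

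\begin{lemma}\label{pers}
If $\d'$ is small enough, then $\P_{\nu_{r_+}}(\s_{R^{1/4}}\in\cG)\to1$.
\end{lemma}

\begin{proof}
Put $E_0=\Phi(r_+)+\d'R$, which is at most $|W|R-cR$ for small $\d'$. By Lemma~\ref{rough}, the stationary dynamics visits $\{E\ge E_0\}$ before time $2t_1$ with probability at most $e^{-\Phi(r_+)-\d'R/2}$. The density bound behind \eqref{dens} shows that, started from $\nu_{r_+}$, it does so with probability $o(1)$.

Suppose that it does not. Initially there is a contour of area more than $A_c$. By Lemma~\ref{flip}, a flip that leaves no such contour would produce an energy above $E_0$. So at all times there is a contour $\g$ of area $|W|a^2$, with $R<a\le(1+\d)R+C$. By \eqref{en},
\[
\Phi(a)-C\sqrt R\le E(\g)\le E_0\le\Phi((1+\d)R)+C\d'R .
\]
For small $\d'$ this forces $a\ge(1+\d/2)R$ and $S(\g)\le2|W|a+C\d'R$. By Lemma~\ref{close}, the configuration is in $\mathcal S$. The Markov property at time $R^{1/4}$ completes the proof.
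\end{proof}

\begin{lemma}\label{hit}
With $\lambda_*=cR^{-1}e^{-|W|R}$, the dynamics in $V$ satisfies
\[
\P_\boxminus(T_\cG\le t_0+t)\ge1-e^{-\lambda_*t}-e^{-R^2}\qquad\text{for all }t\ge0 .
\]
\end{lemma}

\begin{proof}
By \eqref{tails} it suffices to show that $\lambda=\lambda(\cG)\ge\lambda_*$. We may assume that $\lambda\le e^{-|W|R}$. Let $\varphi$ be the minimizer in \eqref{ray} with $\varphi(\boxminus)=1$. Put $f_0=1-\varphi$ and $f=P_{R^{1/4}}f_0$. Then $f_0$ is increasing and $\cE(f_0)\le\lambda$. Lemma~\ref{pers} gives $\nu_{r_+}(f)\to1$.

Next, $\mu(\varphi)\ge\E_\boxminus\varphi(\s_{t_0})-o(1)\ge e^{-\lambda t_0}-o(1)$, so $\mu(f)\to0$. The variance of $f$ under $\mu$ is at most $\lambda\,\trel(V)\le e^{-7|W|R/8}$. Since $\Phi(r_-)\le\frac34|W|R$, Chebyshev's inequality and \eqref{dens} give $\nu_{r_-}(f)\to0$. Now apply Proposition~\ref{lower}.
\end{proof}

\subsection{Growth of the droplet}

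Let $b'>b\ge2$ and $V'=b'RW\cap\Z^2$, with minus boundary conditions. We first check that
\begin{equation}\label{eq}
\mu^-_{V',s}(\cD_b)\to1 .
\end{equation}
Outside $\cD_b$, every large contour has $S(\g)\ge[2-o(1)]A(\g)/(bR)$. Since $A_+\le|V'|$, this gives
\[
E(\s)\ge-(1-2/b)\,b'^2|W|R-o(R)\ge\Phi(b'R)+cR .
\]
On the other hand, \eqref{mass} and \eqref{one} show that in $V'$ we have $\mu_0(\rho)\ge e^{-\Phi(aR)-o(R)}$ for every fixed $a\in(0,b')$. So \eqref{eq} follows from Lemma~\ref{rough}.

We use the following part of \cite[Theorem 1]{GMV}, in our notation.

\begin{quote}
\emph{Let $\b>\b_c$ and $b'>2$. For all small $\e>0$ there is a $b_-<1$ with the following property. Kill the dynamics in $V'$ at rate $e^{-\e/h}$ while some external contour surrounds a translate of $b_-RW$, and let $\zeta$ be the killing time. Then:\\
(i) for a suitable initial distribution, $\zeta/\tmix$ converges in law to an exponential variable of mean one;\\
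(ii) uniformly in the initial distribution, the total variation distance between the law of $\s_\zeta$ and $\mu^-_{V',s}$ tends to zero.}
\end{quote}

Choose $\e$ such that $t_1e^{-\e/h}\to\infty$. The dynamics in $V'$, from any initial state, dominates the dynamics in $V$ started from $\boxminus$. Once the latter has hit $\cG$, both stay in $\mathcal S$ for a time $t_1$ with probability at least $\frac12$. A killing clock started at $T_\cG$ therefore rings within time $t_1$ with probability at least $\frac12-o(1)$. By (ii) and \eqref{eq}, the configuration at the ring is in $\cD_b$ with probability $1-o(1)$. With Lemma~\ref{hit} we obtain, in $V'$ and for every initial state,
\begin{equation}\label{box}
\min\big\{\P(T_b\le t_0+t+t_1),\ \P(\zeta\le t_0+t+t_1)\big\}\ge\tfrac13\big(1-e^{-\lambda_*t}-e^{-R^2}\big).
\end{equation}

\subsection{Proof of Theorem \ref{main}}

Recall that $R\asymp1/h$ and $|W|R=\G/h$. Proposition~\ref{upper} is the upper bound in (a). With \eqref{tails} it also gives the lower bound in (b).

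For the other two bounds we may assume that $b\ge2$, since $T_b$ increases with $b$. For $K$ large, $\L$ contains $k\asymp|\L|/R^2$ disjoint translates of $V'$. The dynamics on $\L$ dominates the $k$ independent dynamics in these sets with minus boundary conditions.

Take $t=1/\lambda_*$ in \eqref{box}. By submultiplicativity, the tail of $T_b$ in each translate decays at rate at least $c\lambda_*$. Hence $\lambda_b(\L)\ge ck\lambda_*\asymp|\L|R^{-3}e^{-|W|R}$. This proves (a).

If $|\L|\le e^{\theta/h}$, take $t=1/(k\lambda_*)$, which exceeds $t_0+t_1$ by \eqref{times}. By \eqref{box}, each translate reaches $\cD_b$ by time $2t$ with probability at least $1/(8k)$. So $\P_\boxminus(T_b>2t)\le e^{-1/8}$ on $\L$, and submultiplicativity gives $\E_\boxminus(T_b)\le Ct$. This proves (b).\qed

\subsection{Proof of Theorem \ref{mix}}

Let $V'$ be the box in the theorem, and use the above with the set $\cD_2$. By \eqref{box}, $\P(\zeta\le2/\lambda_*)\ge\frac15$ for every initial state. Statement (i) then gives $\tmix\le C/\lambda_*$.

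Conversely, the dynamics in $V'$ is dominated by the dynamics on a torus of side $CR$. By Proposition~\ref{upper} and \eqref{tails}, $\P_\boxminus(T_2\le c/\lambda_*)\le\frac1{10}$ for small $c$. In view of \eqref{eq}, this gives $\tmix\ge c/\lambda_*$.\qed

\appendix

\section{Appendix: small clusters in a field}\label{appA}

We prove Lemma~\ref{field}. Estimates of this kind appear in \cite{SS,IS}. For $u<0$, the GHS inequality bounds the logarithm of the left-hand side by $\frac12u^2\operatorname{Var}(M)\le C$.

Let $u>0$, and let $\mathcal A$ be the decreasing event in the lemma. After integration over the field, it suffices to show that
\[
\mu^-_{V,u}(\s(x)\mid\mathcal A)\le\mu_V^-(\s(x))+Cu,\qquad0<u\le2s .
\]
Let $B_n$ be the ball of radius $n$ around $x$, and put $a_n(u)=\mu^-_{V\cap B_n,u}(\s(x))$, which increases with $n$. Condition on the plus clusters that meet the complement of $B_{2D}$. On $\mathcal A$ they do not reach $x$. By the FKG inequality, the left-hand side is therefore at most $a_{2D}(u)$.

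For $n\le2D$, the disagreement coupling and \eqref{decay} give
\[
a_{2n}(u)-a_n(u)\le Ce^{Cun^2-cn}\le Ce^{-cn/2}.
\]
Hence $a_{2D}(u)\le a_n(u)+u$ for $n=C\log(1/u)$. Finally, since covariances at zero field are summable, Taylor's formula gives $a_n(u)\le a_n(0)+Cu+Cu^2n^4\le\mu_V^-(\s(x))+Cu$.\qed

\section{Appendix: the renewal structure}\label{appB}

We prove Proposition~\ref{ren}. The passage from exponential mixing to exact renewal uses the random-memory device of \cite{CFF}, which was brought into Ornstein--Zernike theory by Ott and Velenik \cite{OV}.

\step{1.\ Cone points.}
Consider the subcritical random-cluster model with cluster weight $2$ and connectivity function $g$. Condition on $0\leftrightarrow x$, and let $t\in\partial W$ satisfy $t\cdot x=\tau(x)$. Campanino, Ioffe and Velenik \cite[Section 2]{CIV} prove the following, with constants uniform in $x$. Except with probability $Ce^{-c|x|}$, the cluster is a concatenation at $c|x|$ or more cut vertices $y$ between $0$ and $x$, such that its parts before and after $y$ lie in $y\mp\{w\colon t\cdot w\ge\kappa_0|w|\}$.

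A uniformly chosen set of open edges whose odd vertices are $0$ and $x$ has the law given by the high-temperature expansion of $g(x)$. Its path from $0$ to $x$ lies in the cluster. Take $\kappa\le\kappa_0/2$. If $t$ is close to $t_0$, then all these cut vertices are cone points of the path. If $t$ is not close to $t_0$, then $g(x)e^{t_0\cdot x}\le e^{-c|x|}$. Paths whose diameter exceeds a large multiple of $|x|$ are controlled by (Q3). Altogether, for some $\nu_1>0$,
\begin{equation}\label{gap}
\sum q(\o)\,e^{t_0\cdot X(\o)+\nu_1d(\o)}\le C,
\end{equation}
the sum being over paths with at most $\nu_1d(\o)$ interior cone points. This gives the second half of (R2).

For small $\kappa$, the interior of $\cY$ contains a unit lattice vector $e$. Consider straight paths in the direction $e$, and long straight paths with one perpendicular step in the middle. They give (R4).

\step{2.\ Random memory.}
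A confined path is uniquely a word $a_1\cdots a_n$ in \emph{letters}, that is, confined paths without interior cone points. Put $q(a\mid w)=q(wa)/q(w)$, with $q(a\mid\emptyset)=q(a)$. For $0\le k<i$ define
\[
q_k(i)=\inf_wq(a_i\mid w\,a_{i-k}\cdots a_{i-1}),
\]
where $w$ ranges over all words, including the empty one. For $k=0$ we multiply this by $\frac12$. Then $q_k(i)$ increases with $k$ and depends only on $a_{i-k},\dots,a_i$. By (Q2) and cone confinement, the quantities in the infimum differ by a factor at most $1+Ce^{-ck}$. Hence $\prod_iq_{i-1}(i)$ lies between $q(a_1\cdots a_n)/C$ and $q(a_1\cdots a_n)$.

With $q_{-1}=0$, expand
\[
\prod_iq_{i-1}(i)=\sum_{0\le k_i<i}\ \prod_i\big[q_{k_i}(i)-q_{k_i-1}(i)\big].
\]
A term has a \emph{cut} before letter $i\ge2$ if $k_j\le j-i$ for all $j\ge i$. Let $p(a_1\cdots a_n)$ be the sum of the terms without cuts. It is positive because of the factor $\frac12$. Terms factorize at cuts, and this gives (R1).

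After normalization, the $k_i$ are independent. They are dominated by i.i.d.\ variables that have an exponential tail and an atom at $0$. Cuts occur at the zeros of the sequence $O_i=\max(O_{i+1}-1,k_i)$, read from right to left. For the dominating variables this is a Markov chain whose return time to $0$ has an exponential tail. Therefore $p(a_1\cdots a_n)\le Ce^{-cn}q(a_1\cdots a_n)$. By (Q3), the paths of diameter at most $d$ satisfy $\sum qe^{t_0\cdot X}\le Cd^2$. Together with \eqref{gap}, this proves (R2).

\step{3.\ Normalization.}
The function $P(t)=\sum p(\o)e^{t\cdot X(\o)}$ is analytic for $|t-t_0|<\nu$. Cut paths at their first and last interior cone points. By (Q2), (Q3), (R1) and (R2), the series $\sum_xg(x)e^{t\cdot x}$ converges if and only if $P(t)<1$. This series converges in the interior of $W$ and diverges outside $W$. So $P=1$ on $\partial W$, and $v=\nabla P$ is normal to $\partial W$. Since all displacements lie in $\cY$, the vector $v$ is non-zero and points outward. This proves (R3).\qed

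\section{Appendix: relaxation times}\label{appC}

We follow the block method of \cite{M,SS}. Suppose that a set of diameter at most $n$ is partitioned into layers $1,\dots,J$ with two properties.
\begin{itemize}
\item[(a)] The sites of any two consecutive layers can be ordered so that at most $w$ edges join an initial segment to the rest.
\item[(b)] For $1<j<J$, the conditional law of the layers before $j$, given the layers after $j$, varies by at most $\frac12$ in total variation.
\end{itemize}
Then $\trel\le C^Jn^Ce^{Cw}$. Indeed, by canonical paths \cite{M}, two consecutive layers have relaxation time at most $n^Ce^{Cw}$ for any boundary condition. Cover the first $j+1$ layers by the two blocks $\{1,\dots,j\}$ and $\{j,j+1\}$. By (b), updating the first block and then the second couples any two configurations with probability at least $\frac12$. So the block dynamics has a bounded relaxation time, and each added layer costs a constant factor.

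\medskip\noindent
\emph{Proof of Lemma~\ref{strip}.}
The field changes $\trel$ by a bounded factor, so we set it to zero. The last layer consists of the sites within distance $\e n$ of $\ell$. The other layers are pairs of strips of width $\e n$, ordered by decreasing distance to $\ell$. Then (a) holds with $w=C\e n$, and at most $C/\e$ layers are non-empty.

For (b), the two sides of $\ell$ are independent, so consider the minus side. By the disagreement coupling and the FKG inequality, it suffices to consider a square of side $10n$, in an arbitrary orientation, with plus boundary conditions on one side and minus on the others. We must show that the interface between the two corners $a,a'$ stays within $\e n/2$ of that side with probability tending to one.

By (Q3), the interfaces through a point $y$ have weight at most $Ce^{-\tau(y-a)-\tau(a'-y)}$. If $y$ is at distance at least $\e n/2$ from the side, then this is at most $e^{-\tau(a'-a)-c_\e n}$, by strict convexity. The total weight is at least $cg_G(a,a')\ge e^{-\tau(a'-a)-o(n)}$. The last bound follows from Griffiths' inequality, applied along a chain of points slightly inside the square.\qed

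\medskip\noindent
\emph{Proof of Lemma~\ref{disc}.}
The first layer is $(1+\d)RW\setminus(1-3\d)RW$. It is followed by annuli of radial width $\d R$, and finally by a central droplet of radius between $\d R$ and $2\d R$. Ordering sites by angle gives (a) with $w=C\d R$.

For (b), put plus spins on the core $rW$, where $\d R\le r\le(1-4\d)R$. By the disagreement coupling, it suffices to show that the outer contour of the cluster of the core stays in $(r+\d R/2)W$ with probability tending to one.

Use the loop weights $q_G$ of the annulus, and replace $\rho$ by
\[
\exp\big(s[M+m|V|-(1-m)|rW\cap\Z^2|]\big),
\]
where $V$ is the whole box and $M$ includes the core. Both boundaries have length $O(R)$, so their effect on the mean of $sM$ is bounded. Therefore \eqref{one} and the proof of Lemma~\ref{rough} apply to the configurations with a plus core.

A contour that surrounds the core and leaves $(r+\d R/2)W$ has $r+cR\le\rad\le(1+\d)R+C$. Since $\Phi$ is concave and $\Phi((1+\d)R)=\Phi((1-\d)R)$, \eqref{en} gives $E(\s)\ge\Phi(r)+c'R$. These configurations thus have weight at most $e^{-\Phi(r)-c'R/2}$. On the other hand, apply \eqref{mass} at radius $r+2\d'R$, with $\d'$ arbitrarily small. (Proposition~\ref{flow} does not use the present lemma.) By (Q1) and \eqref{one}, the total weight is at least $e^{-\Phi(r)-C\d'R}$. This proves (b).\qed

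\end{document}
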